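\documentclass[aps,prl,twocolumn,longbibliography]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sd}{\mathsf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}

\begin{document}
\title{Parametric correlations of all orders in non-Hermitian quantum chaos:\\ a replica-free approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Microscopic parametric correlations of complex spectra have so far been obtained at the two-point level only, by replica continuation. We determine them rigorously and to all orders for the Gaussian ensembles of the three bulk classes A, AI$^\dag$ and AII$^\dag$. Near any bulk point, the spectra at finitely many parameter values converge, in law and with all moments, to the zeros of one explicit family of random entire functions. An exact finite-size identity with Dyson's circular ensembles then expresses the two-point function and the parametric number covariance through the Wigner--Dyson form factor. This proves the class A formula of Fyodorov and Lacroix-A-Chez-Toine, the two-time kernels conjectured by Fyodorov for the other two classes, and the static pair correlations predicted by Chen, Xiao, Liu and Ryu. The law of the eigenvector non-orthogonality factor follows in each class.
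\end{abstract}
\maketitle

Random matrices have been the yardstick for quantum chaos since the work of Bohigas, Giannoni and Schmit \cite{BGS}, and some of their finest predictions concern the motion of levels under an external parameter. For Hermitian ensembles the two-point parametric correlator was found by Simons and Altshuler \cite{SA}. Because the levels perform an autonomous Brownian motion, correlations at many parameter values are accessible as well \cite{NF}.

For dissipative systems the yardstick is non-Hermitian \cite{GHS}, and three types of bulk statistics are distinguished \cite{HKKU}. They are represented by complex symmetric (AI$^\dag$), complex Ginibre (A) and complex self-dual (AII$^\dag$) matrices, which we label by $\beta=1,2,4$. The eigenvalues now fail to evolve autonomously, since their increments involve overlaps of left and right eigenvectors \cite{CM,BD}. In class A their dynamics is understood rigorously on mesoscopic scales \cite{BCH} and for the spectral radius \cite{MM}.

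The microscopic bulk regime was opened by Fyodorov and Lacroix-A-Chez-Toine \cite{FL}, who used replicas to obtain the two-point function and the number covariance in class A. Chen, Xiao, Liu and Ryu \cite{CXLR} then found, also by replicas, the static pair correlations in AI$^\dag$ and AII$^\dag$. Combining the two, Fyodorov \cite{F26} conjectured the two-time kernels in these classes. He also announced a Kac--Rice derivation, with Cuppone, of the class A two-point formula. The replica results rest on continuing the replica number to zero and exchanging that step with the large-size limit. As noted in \cite{F26}, they give no information on three or more points. We know of no earlier proof that a bulk limit exists for $\beta=1,4$, even at a fixed parameter. In this paper we construct the limit in all three classes, for any number of points and parameter values.

Call $G=H+iH'$ \emph{standard} if $H,H'$ are independent GOE, GUE or GSE matrices of order $N$, scaled so that $\av{|G_{jj}|^2}=1$. For $\beta=4$ the entries are $2\times2$ blocks, and each degenerate pair of eigenvalues or singular values is counted once. We write $\Delta$ for the determinant if $\beta=1,2$, and for the quaternion determinant (a Pfaffian) if $\beta=4$. With $\nu=\beta N/2$, the spectrum of $X=G/\sqrt\nu$ fills the unit disk. Let $X(t)$ be the stationary Ornstein--Uhlenbeck process with this marginal and with correlation coefficient $\alpha=e^{-|t-t'|/2}$. Two of its values form the pair $X_1$, $X_\alpha=\alpha X_1+\sqrt{1-\alpha^2}X_2$ of \cite{FL}. We fix $|z_0|<1$, put $r=1-|z_0|^2$, and probe the eigenvalues $z_n(t)$ by
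\begin{equation}\label{lin}
{\cal N}_a[f]=\sum_{n=1}^N f\Big(\sqrt N\,\big[z_n\big(\tfrac{a}{rN}\big)-z_0\big]\Big),\quad a\ge0 .
\end{equation}

The limit is built from three independent ingredients. The first is the hard-edge process $\xi_1<\xi_2<\dots$, the limit in law of $N\sigma_j^2$ for the smallest singular values $\sigma_j$ of a standard matrix \cite{RR}. The second is an infinite standard array $G$. The third is a Brownian motion $B(a)$ of such arrays, with $B(1)$ standard. Define
\begin{equation}\label{F}
F_a(\zeta)=\sum_{I}\frac{\Delta\big([B(a)-\zeta G]_I\big)}{\prod_{j\in I}\sqrt{\xi_j}},
\end{equation}
where $I$ runs over finite sets of indices, $[\,\cdot\,]_I$ is the principal submatrix, and the empty set contributes $1$. The partial sums over $I\subset\{1,\dots,m\}$ converge to a random entire function of $\zeta$, which is not identically zero.

Our main result is the following. \emph{Let $\beta\in\{1,2,4\}$, $|z_0|<1$ and $a_1,\dots,a_k\ge0$, not necessarily distinct. Let $f_1,\dots,f_k$ be bounded, compactly supported and almost everywhere continuous. Then, as $N\to\infty$,}
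\begin{equation}\label{main}
\big({\cal N}_{a_i}[f_i]\big)_{i\le k}\longrightarrow
\Big(\sum_{\zeta:\,F_{a_i}(\zeta)=0}f_i(\zeta)\Big)_{i\le k}
\end{equation}
\emph{in law and with all joint moments. If the $a_i$ are distinct, the $k$-point density correlation function also converges locally uniformly.} The latter limit is the finite-dimensional integral \eqref{Rlim} of the Supplementary Material, up to normalization. In particular, the position $z_0$ affects local statistics of every order only through the unit of time $1/(rN)$.

The mean density of zeros is $1/\pi$. To find their two-point function we use an exact identity. For standard $G,G'$ with correlation coefficient $0\le\alpha<1$, every $N$, and all \emph{real} $s,s'>-1$,
\begin{multline}\label{dual}
\frac{\av{|\Delta(G)|^{2s}|\Delta(G')|^{2s'}}}{\av{|\Delta(G)|^{2s}}\av{|\Delta(G')|^{2s'}}}\\
=\Big\langle\prod_{j=1}^N(1-\alpha e^{i\theta_j})^{s}(1-\alpha e^{-i\theta_j})^{s'}\Big\rangle_{{\rm C}\beta{\rm E}} .
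\end{multline}
The phases on the right have Dyson's circular density $\propto\prod_{j<l}|e^{i\theta_j}-e^{i\theta_l}|^\beta$. One can differentiate at $s=s'=0$ without any continuation, and this brings in the Wigner--Dyson form factors
\begin{align}
K_1(\lambda)&=2\min(\lambda,1)-\lambda\ln\frac{2\lambda+1}{\max(1,2\lambda-1)},\nonumber\\
K_2(\lambda)&=\min(\lambda,1),\label{K}\\
K_4(\lambda)&=\min\big(\tfrac\lambda2,1\big)-\tfrac\lambda4\,\mathbf 1_{\lambda<2}\ln|1-\lambda| .\nonumber
\end{align}
Let $\rho_\alpha$ be the eigenvalue density of $X_\alpha$, normalized to unit mass. Take $\alpha=1-v^2/2N$ and $z_{1,2}=z_0+O(N^{-1/2})$, with $a=rv^2>0$ and $u=N|z_1-z_2|^2$ fixed. Then the covariance of $\rho_1(z_1)$ and $\rho_\alpha(z_2)$ tends to $c_a(u)/\pi^2$, where
\begin{equation}\label{c}
\begin{split}
c_a(u)&=\frac{\partial^2}{\partial u^2}\big[u^2\,{\cal K}_\beta(a+u)\big],\\
{\cal K}_\beta(x)&=\int_0^\infty K_\beta(\lambda)\,e^{-\lambda x}\,d\lambda .
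\end{split}
\end{equation}
At $a=0$ the same formula holds after integration against test functions, with the usual contact term added. Thus $1+c_0(u)$ is the static pair correlation.

Finally, let $n_\alpha$ count the eigenvalues of $X_\alpha$ in the disk $|z-z_0|\le\sqrt{y/N}$, so that $\av{n_\alpha}\to y$. The parametric number covariance is, in all three classes,
\begin{multline}\label{var}
\lim_{N\to\infty}\av{(n_1-n_\alpha)^2}=4y^2\int_0^\infty K_\beta(\lambda)\,(1-e^{-a\lambda})\\
\times e^{-2\lambda y}\big[I_0(2\lambda y)-I_1(2\lambda y)\big]\,d\lambda .
\end{multline}

{\it Comparison with replica predictions}. The Laplace transforms of \eqref{K} are
\begin{align}
{\cal K}_2(x)&=(1-e^{-x})/x^2,\nonumber\\
{\cal K}_1(x)&=2{\cal K}_2(x)+\frac{d}{dx}\Big[\frac{2\sinh(x/2)}{x}E_1(x/2)\Big],\label{closed}\\
{\cal K}_4(x)&=\frac{e^{-x}}{2x^2}\big[(1+x)\,{\rm Shi}(x)+\sinh x\big],\nonumber
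\end{align}
with $E_1$ the exponential integral and Shi the hyperbolic sine integral. These are the three kernels of \cite{F26}. Hence \eqref{c} proves the two-time conjecture made there and, at $a=0$, the bulk formulas of \cite{CXLR}. For $\beta=2$, writing $K_2=1-(1-\lambda)_+$ and integrating by parts gives
\[
c_a=\frac{2a^2}{x^3}-e^{-x}-\int_0^1\big[a(2+a)\lambda^2-a^2\lambda^3\big]e^{-\lambda x}d\lambda
\]
with $x=a+u$, which is the result of \cite{FL}.

{\it Method of derivation}. The proof has three steps, given in full in the Supplementary Material.

At $z_0=0$ we pass to the singular vectors of $X(0)$. In that basis the unit matrix becomes a circular-ensemble matrix, whose small corners are nearly Gaussian. A shift of the spectral variable therefore acts like one more Gaussian perturbation, which explains why $u$ and $a$ add in \eqref{c}. Expanding in principal minors, a device borrowed from \cite{BCG}, leads to \eqref{F}. The same limit arises for a pencil of two Gaussian matrices, to which \eqref{dual} applies exactly. For $\beta=2$ that pencil is the spherical ensemble \cite{Kri}. Hard-edge determinant fields were recently used for matrix ratios by Vianna \cite{Via}, and we claim no priority for this first step in class A.

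At $z_0\ne0$ the invariance behind this argument is lost. We write the $k$-point function as a Kac--Rice integral over eigenvectors, in the spirit of \cite{MO,FKR}. It contains only positive integer moments of determinants, for which the fermionic duality and saddle point of \cite{NK,FL,F26} are rigorous. We need not evaluate the limiting integral. It suffices to show that $z_0$ enters only through the product of $r$ with the time differences.

The Kac--Rice integral requires the $k$ matrices to have a joint density. We arrange this by adding a weak independent noise to each, and remove the noise using subharmonicity of $\ln|\Delta|$ and a monotonicity property of singular values. This step gives access to coinciding times.

{\it Discussion and open problems}. Our results concern Gaussian ensembles. The universality conjectured in \cite{FL} for other distributions and dynamics is not proved here, although \eqref{F} now supplies the candidate limit at all orders. The spectral edge $r\to0$, where the saddle point degenerates, is not covered either, and neither are perturbations of finite rank. It would also be useful to extend \eqref{dual} to three or more matrices, since this could reduce the higher correlations to formulas as simple as \eqref{c}.

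\section{End Matter}
\setcounter{equation}{0}
\renewcommand{\theequation}{A\arabic{equation}}
\subsection*{Appendix: The non-orthogonality factor in the three classes}

Let $O_{nn}$ be the squared Frobenius norm of the spectral projector of $z_n$, divided by the rank of that projector. For $\beta=1,2$ this is the Chalker--Mehlig factor \cite{CM}. In the notation of the Supplementary Material the projector is $\be\be^\#/(\be^\#\be)$, so that $O_{nn}=|\be^\#\be|^{-2}$.

Take $k=1$ in Sec.~\ref{sec:KR}. The parameter $\Theta$ then only rescales the matrix by $1+O(1/N)$. The variable $g$ is a complex number, and $O_{nn}=\nu r/|g|^2$. A bounded continuous function of $g$ may be inserted in the Kac--Rice integral without affecting the dominated convergence. The limiting integrand \eqref{Rlim} depends on $g$ only through the factor $|g|^2e^{-|g|^2}$. Consequently, for an eigenvalue conditioned to lie at $z_0$, the variable $x=2O_{nn}/[\beta N(1-|z_0|^2)]$ has the limiting density
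\begin{equation}
{\cal P}(x)=x^{-3}e^{-1/x},\qquad \beta=1,2,4 .
\end{equation}
This is known for $\beta=2$ \cite{BD,F18} and $\beta=1$ \cite{AFS}. For $\beta=4$ an inverse-gamma law was conjectured in \cite{F26}; see also \cite{CXR} for overlap statistics in these classes.

\onecolumngrid
\newpage
\setcounter{secnumdepth}{2}
\setcounter{section}{0}\renewcommand{\thesection}{S\arabic{section}}
\setcounter{equation}{0}\renewcommand{\theequation}{S\arabic{equation}}
\begin{center}\large\bfseries Supplementary Material\end{center}

\section{Notation and quoted results}

Let ${\cal A}$ be the algebra of scalar ($\beta=1$), diagonal ($\beta=2$) or arbitrary ($\beta=4$) complex $2\times2$ matrices. Its complex dimension is $\beta$. A matrix over ${\cal A}$ is viewed as a complex matrix of doubled size, to which $\Tr$ and $\det$ refer, and $\tr=\frac12\Tr$. Let $J$ be block diagonal with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and put $M^\#=JM^TJ^{-1}$. For any $M=M^\#$ put $\Delta(M)={\rm Pf}(JM)$, so that $\Delta^2=\det$. The three classes are
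\[
{\cal S}_N=\{M\in{\cal A}^{N\times N}:M^\#=M\},\qquad \|M\|^2=\tr M^\dag M,\qquad d_N=\dim_{\mathbb C}{\cal S}_N=Np,\quad p=1+\tfrac\beta2(N-1).
\]
Indeed, for $\beta=1,2$ a reordering gives $M=Y\oplus Y^T$ with $Y$ symmetric or arbitrary, and $\Delta(M)=\det Y$. A standard matrix has density $\pi^{-d_N}e^{-\|M\|^2}$. Unitary $U\in{\cal A}^{N\times N}$ act by the \emph{rotations} $M\mapsto U^\#MU$, which preserve $\|M\|$ and $|\Delta(M)|$. Constants $C$ never depend on $N$. We use the following known facts.

(a) \emph{Singular values} \cite{For}. Every $M\in{\cal S}_N$ is a rotation of ${\rm diag}(\sigma_j)$ with $0\le\sigma_1\le\dots\le\sigma_N$. For standard $M$ the rotation can be taken Haar distributed and independent of the $\sigma_j$. The $x_j=\sigma_j^2$ have density $\propto\prod_{i<j}|x_i-x_j|^\beta\prod_je^{-x_j}$. For fixed $m$, $(Nx_j)_{j\le m}$ converges in law to $(\xi_j)_{j\le m}$; this is Theorem 1 of \cite{RR} with Laguerre parameter $2/\beta-1$. For $n$ unordered points with the weight $e^{-x}$ replaced by $x^se^{-x}$, Aomoto's formula \cite{Aom,For} reads $\av{x_1\cdots x_l}=\prod_{j=1}^l[s+1+\frac\beta2(n-j)]$. In particular, a standard matrix of order $l$ has
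\begin{equation}\label{gam}
\av{|\Delta(G)|^2}=\prod_{j=0}^{l-1}\big(1+\tfrac\beta2j\big)\le2^l\,l! .
\end{equation}

(b) \emph{Circular ensembles} \cite{For,Haa}. For Haar $U$, the matrix $W=U^\#U$ is C$\beta$E. If $N\ge2k$, its corner $w\in{\cal S}_k$ has density proportional to
\begin{equation}\label{corner}
\det(1-w^\dag w)^{\beta(N-2k+1)/4-1/2},\qquad w^\dag w<1 .
\end{equation}
Hence $\sqrt\nu\,w$ is asymptotically standard. The quantities $\tau_N(l)=\langle|\sum_je^{il\theta_j}|^2\rangle$ equal $\min(l,N)$ for $\beta=2$, and
\begin{equation}\label{tau}
\tau_N^{\beta=1}(l)=2\min(l,N)-\sum_{j=1}^{\min(l,N)}\frac{l}{l+\frac{N+1}2-j},\qquad
\tau_N^{\beta=4}(l)=\begin{cases}\frac l2+\frac l4\sum_{j=1}^l\frac1{N+\frac12-j},&l\le2N,\\ N,&l>2N.\end{cases}
\end{equation}

(c) \emph{Faraut--Kor\'anyi theory} \cite{FK}. Under rotations the holomorphic polynomials on ${\cal S}_N$ split into inequivalent irreducible spaces ${\cal P}_\kappa$. These are labelled by partitions with at most $N$ parts, and have degree $|\kappa|$ and dimension $n_\kappa$. They are mutually orthogonal for every rotation-invariant measure. Put $(s)_\kappa=\prod_{(i,j)\in\kappa}[s-\frac\beta2(i-1)+j-1]$ and $m_s=\av{|\Delta(G)|^{2s}}$. For $f\in{\cal P}_\kappa$ and $s>-1$,
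\begin{equation}\label{FK1}
\av{|\Delta(G)|^{2s}|f(G)|^2}=m_s\frac{(p+s)_\kappa}{(p)_\kappa}\av{|f(G)|^2},\qquad
\av{|f(W)|^2}=\frac{\av{|f(G)|^2}}{(p)_\kappa}.
\end{equation}
The reproducing kernels $\mathsf k_\kappa$ of ${\cal P}_\kappa$ for the standard Gaussian measure satisfy
\begin{equation}\label{FK2}
e^{\tr M'^\dag M}=\sum_\kappa\mathsf k_\kappa(M,M'),\qquad
\Delta(1-M)^{-s}=\sum_\kappa(s)_\kappa\mathsf k_\kappa(M,1)\quad(M^\dag M<1),\qquad
\mathsf k_\kappa(1,1)=\frac{n_\kappa}{(p)_\kappa}.
\end{equation}

\section{Computation of the generating function}

Here we prove \eqref{dual}. Write out the joint Gaussian density of $G,G'$ and rescale both matrices by $\sqrt{1-\alpha^2}$. The left side of \eqref{dual} becomes $(1-\alpha^2)^{N(p+s+s')}$ times the following average over independent standard $G_1,G_2$:
\[
\frac{\big\langle|\Delta(G_1)|^{2s}|\Delta(G_2)|^{2s'}\,|e^{\alpha\tr G_2^\dag G_1}|^2\big\rangle}{m_sm_{s'}}
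=\sum_\kappa\alpha^{2|\kappa|}n_\kappa\frac{(p+s)_\kappa(p+s')_\kappa}{(p)_\kappa^2}
=\av{\Delta(1-\alpha W)^{-p-s}\,\overline{\Delta(1-\alpha W)^{-p-s'}}}.
\]
Both equalities follow from \eqref{FK1}, \eqref{FK2} and orthogonality. In terms of the eigenvalues $w_j=e^{i\theta_j}$ of $W$, the left side of \eqref{dual} is thus
\[
\Big\langle\prod_j\Big[\frac{1-\alpha^2}{|1-\alpha w_j|^2}\Big]^{p}\Big[\frac{1-\alpha^2}{1-\alpha w_j}\Big]^{s}\Big[\frac{1-\alpha^2}{1-\alpha\bar w_j}\Big]^{s'}\Big\rangle .
\]
Substitute $w_j'=(\alpha-w_j)/(1-\alpha w_j)$. The measure $\prod|w'_i-w'_j|^\beta\prod d\theta_j'$ equals the unprimed measure times the product of the factors with exponent $p$. Also $1-\alpha w_j'=(1-\alpha^2)/(1-\alpha w_j)$. This proves \eqref{dual}.

Differentiating at $s=s'=0$ gives ${\rm Cov}(\ln|\Delta(G)|^2,\ln|\Delta(G')|^2)=\sum_{l\ge1}\alpha^{2l}\tau_N(l)/l^2$, and $\alpha\to1$ gives the variance. By \eqref{tau}, $\tau_N(\lceil\lambda N\rceil)/N\to K_\beta(\lambda)$ for $\lambda\neq1$. Moreover $\tau_N(l)\le C\min(l,N)\,[1+\ln_+\frac{N}{1+|l-N|}]$. So if $N(1-\alpha^2)\to x$, dominated convergence yields
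\begin{equation}\label{D}
\tfrac12{\rm Var}\Big(\ln\Big|\frac{\Delta(G')}{\Delta(G)}\Big|^2\Big)=\sum_{l\ge1}\frac{1-\alpha^{2l}}{l^2}\tau_N(l)\longrightarrow D(x)=\int_0^\infty\frac{1-e^{-\lambda x}}{\lambda^2}K_\beta(\lambda)\,d\lambda .
\end{equation}
By monotonicity the convergence is locally uniform in $x\ge0$.

\section{Scaling regime at the origin}\label{sec:origin}

Let $Z(a)=G_0+N^{-1/2}B(a)$ in ${\cal S}_N$, with $G_0$ standard. The stationary process can be realized as
\begin{equation}\label{OU}
\sqrt\nu\,X(t)=e^{-t/2}Z\big(N(e^t-1)\big).
\end{equation}
Consider $F_a^N(\zeta)=\Delta(Z(a)-\zeta A/\sqrt N)/\Delta(G_0)$ for two choices of $A$. If $A=\sqrt\nu\,1$, its zeros are the eigenvalues of $Z(a)/\sqrt\nu$ magnified by $\sqrt N$. If $A$ is an independent standard matrix, we speak of the \emph{pencil}. We show that both choices converge to \eqref{F}.

Rotate $G_0$ to diagonal form and expand in principal minors. With $\xi_j^N=N\sigma_j^2$,
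\begin{equation}\label{FN}
F_a^N(\zeta)=\sum_{I\subset\{1,\dots,N\}}\frac{\Delta([B(a)-\zeta A']_I)}{\prod_{j\in I}(\xi^N_j)^{1/2}}
\end{equation}
in law, jointly in $a$ and $\zeta$. Here $\xi^N,B,A'$ are independent, and $A'$ is $\sqrt\nu\,W$ or standard. By (a) and (b), the part of this sum with $I\subset\{1,\dots,m\}$ converges in law to the corresponding part of \eqref{F}. It remains to control the other terms.

The law of $(B,A')$ is invariant under rotations by diagonal phases. Given $\xi^N$, the terms of \eqref{FN} are therefore orthogonal. Next, the $j$th box of a partition, read row by row, lies in a row of index at most $j$. For $|\kappa|\le N$ this gives $(p)_\kappa\ge\prod_{j\le|\kappa|}\frac{N-j+1}2\ge(N/2e)^{|\kappa|}$. By \eqref{FK1}, every polynomial $f$ of degree at most $l\le N$ obeys $\av{|f(\sqrt\nu W)|^2}\le(4e)^l\av{|f(G)|^2}$. Together with \eqref{gam}, this bounds the mean square of a minor of order $l$ by $c^ll!$, where $c=8e(a+|\zeta|^2)$. Thus, with $e_l$ the elementary symmetric polynomials,
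\begin{equation}\label{Lam}
\av{|F_a^N(\zeta)|^2\,\big|\,\xi^N}\le\Lambda(c):=\sum_{l\ge0}c^l\,l!\;e_l(1/\xi_1^N,\dots,1/\xi_N^N).
\end{equation}
The terms with $I\not\subset\{1,\dots,m\}$ contribute at most $c\,\Lambda(2c)\sum_{j>m}1/\xi^N_j$.

Put $\eta_j=\xi_j^N-\xi_1^N$ for $j\ge2$. The density in (a) factorizes in these variables. It shows that $\xi_1^N$ is exponential with mean one, and that it is independent of the $\eta_j/N$, which are $N-1$ points with weight $x^\beta e^{-x}$. Taking a ratio of two Aomoto averages with $s=\beta-1$, we find
\[
\av{e_l(1/\eta)}=N^{-l}\binom{N-1}{l}\frac{(2/\beta)^l}{(l+1)!}\le\frac{2^l}{l!^2}.
\]
Since $\xi_j^N\ge\eta_j$, we get $\av{\xi_1^Ne_l(1/\xi^N)}\le\av{e_l(1/\eta)}+\av{e_{l-1}(1/\eta)}\le4^l/l!^2$, and so $\av{\xi_1^N\Lambda(c)}\le e^{4c}$. We also have $\av{(\xi_1^N)^{-1/2}}=\sqrt\pi$ and $(\xi^N_{m+1})^{-m}\le e_m(1/\eta)$. The Cauchy--Schwarz and Jensen inequalities now give
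\begin{equation}\label{bounds}
\av{\Lambda(c)^{1/4}}\le2e^{c},\qquad\av{1/\xi_{m+1}^N}\le2e^2/m^2 .
\end{equation}
The supremum of $|F|^2$ over a disk is at most a constant times its integral over a larger disk, for any analytic $F$. Hence the tail of \eqref{FN} tends to zero in probability as $m\to\infty$, locally uniformly in $\zeta$ and uniformly in $N$. By Fatou's lemma the same estimates hold for \eqref{F}, which is therefore well defined. We conclude that $(F^N_{a_i})_{i\le k}\to(F_{a_i})_{i\le k}$ in law as entire functions. The $a_i$ may be replaced here by convergent sequences.

The variable $\ln|F_a^N(0)|^2$ has mean $N\ln(1+a/N)$, and its variance is bounded by \eqref{D}. So $F_a(0)\neq0$ almost surely, and Hurwitz's theorem gives joint convergence in law of the zeros.

Let $n(R)$ count the zeros in $|\zeta|\le R$. For $a=0$ we have $F^N_0(0)=1$, and Jensen's formula gives $e^{n(R)}\le\sup_{|\zeta|\le eR}|F_0^N|$. By \eqref{Lam} and \eqref{bounds},
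\begin{equation}\label{exp}
\sup_N\av{e^{n(R)/2}}<\infty .
\end{equation}
This extends to $a>0$, because $Z(a)$ has the law of $\sqrt{1+a/N}\,G_0$, and to the limit by Fatou's lemma. All joint moments therefore converge too.

For the pencil, $\av{\ln|F_a^N(\zeta)|^2}=N\ln[1+(a+|\zeta|^2)/N]$. Applying $\pi^{-1}\partial\bar\partial$ shows that the zeros of $F_a$ have mean density $1/\pi$.

\section{Correlation functions at a general bulk point}\label{sec:KR}

Let $\Theta$ be a real positive definite $k\times k$ matrix with least eigenvalue $\theta$, and consider
\begin{equation}\label{Mi}
M_i=G+\nu^{-1/2}G_i-\mu_i1,\qquad\mu_i=\sqrt\nu\,z_0+\omega_i,\qquad G_i=\sum_j(\Theta^{1/2})_{ij}G_j' ,
\end{equation}
with $G,G_1',\dots,G_k'$ independent and standard. Let $R_k(\omega)$ be the joint intensity for $G+\nu^{-1/2}G_i$ to have an eigenvalue at $\mu_i$, for each $i\le k$. We prove that
\begin{equation}\label{claim}
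R_k(\omega)=c_{N,k}\,\big[{\cal R}_k(r\Theta,\omega)+o(1)\big],
\end{equation}
where $c_{N,k}$ depends only on $N,k,\beta$ and is bounded in $N$, and ${\cal R}_k$ has no other dependence on $z_0$. Throughout, $\Theta$ and $\omega$ may be sequences converging to such limits. So \eqref{claim} is locally uniform and ${\cal R}_k$ is continuous. In this section $\propto$ hides only positive factors depending on $N,k,\beta$.

\subsection{The Kac--Rice integral}

Almost surely each eigenvalue has one eigenvector $\be\in{\cal A}^N$ with $\be^\dag\be=1$, up to a unitary factor from ${\cal A}$. For $\beta=2$ it comprises the right and left eigenvectors, and for $\beta=4$ it spans the doublet. These classes of vectors form a compact homogeneous manifold of complex dimension $\beta(N-1)$. The equation $M\be=0$ says that the orthogonal projection of $M$ on a subspace of dimension $1+\beta(N-1)$ vanishes. We call this projection the constraint.

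At a solution, rotate $\be$ to the first basis vector, so that $M=0\oplus M'$. Under a variation of $\mu$ and $\be$, the diagonal component of the constraint changes by $-\be^\#\be\,\delta\mu$, where $\be^\#\be$ is a scalar. The other components change by $M'\delta\be+O(\delta\mu)$. The map $\delta\be\mapsto M'\delta\be$ on ${\cal A}^{N-1}$ has complex determinant $\Delta(M')^\beta$. Since the $M_i$ have a joint density, the Kac--Rice formula \cite{AW} applies and gives
\begin{equation}\label{KR}
R_k\propto\int\prod_id\be_i\;\varpi\,\prod_i|\be_i^\#\be_i|^2\,\Big\langle\prod_i|\Delta(M_i')|^{2\beta}\,\Big|\,M_i\be_i=0,\ i\le k\Big\rangle .
\end{equation}
Here $d\be_i$ is the invariant measure and $\varpi$ is the joint density of the $k$ constraints at zero.

Write $(\be_1,\dots,\be_k)=U\binom V0$. The matrix $V=(\bv_1,\dots,\bv_k)$ is the upper triangular Cholesky factor of the Gram matrix $\Gamma=V^\dag V$, and $U$ is Haar and independent of $V$. The diagonal blocks of $\Gamma$ equal $1$. Its off-diagonal blocks have the normalized Wishart density $\propto(\det\Gamma)^{\beta(N-k)/2}$.

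Rotation by $U$ preserves the law of the Gaussian matrices and turns $1$ into $W=U^\#U$. Let $w\in{\cal S}_k$ be the corner of $W$ and $H=1-w^\dag w$. Rotating the last $N-k$ coordinates, we can bring the block below $w$ to the form $\binom{H^{1/2}}{0}$. Unitarity then fixes the next $k$ rows and columns, and by (a) the remaining block can be rotated to $1$:
\begin{equation}\label{W}
W=\begin{pmatrix}w&(H^{1/2})^\#\\H^{1/2}&-w^\dag\end{pmatrix}\oplus1_{N-2k},\qquad w=\frac{g}{\sqrt{\nu r}} .
\end{equation}
The second equation defines $g$. Thus \eqref{KR} is an integral over $\Gamma$ and $g$, and $\be_i^\#\be_i=\bv_i^\#g\bv_i/\sqrt{\nu r}$.

Split $M_i=\left(\begin{smallmatrix}\sa_i&\sbb_i^\#\\ \sbb_i&\sd_i\end{smallmatrix}\right)$ with $\sa_i\in{\cal S}_k$, and mark the same blocks of other matrices by superscripts. The three families of blocks are independent. The constraints read $\sa_i\bv_i=0$ and $\sbb_i\bv_i=0$, so $\varpi=\varpi_\sa\varpi_\sbb$. If $\bn_i$ completes $\bv_i$ to a unitary matrix, then $M_i'$ has the blocks $\sa_i'=\bn_i^\#\sa_i\bn_i$, $\sbb_i'=\sbb_i\bn_i$ and $\sd_i$.

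Finally, write $M_i=M+E_i$ with $M=G-\sqrt\nu z_0W$ and $E_i=\nu^{-1/2}G_i-\omega_iW$. The constraints determine the first $k$ columns of $M$. With $\pi_j$ the projector on the $j$th coordinate, they give
\begin{equation}\label{solve}
\sa_i=\sum_jE_j^\sa L_{ji},\qquad\sbb_i=\sum_jE_j^\sbb L_{ji},\qquad L_{ji}=\delta_{ij}1-V\pi_jV^{-1}.
\end{equation}
We first let $N\to\infty$ at fixed $\Gamma>0$ and $g$, and then justify the exchange with the integral.

\subsection{The Gaussian weights}

Let $(\Theta\circ\Gamma)_{ij}=\Theta_{ij}\Gamma_{ij}$, and set
\[
S=(V^\dag)^{-1}(\Theta\circ\Gamma)V^{-1},\qquad T=V{\rm diag}(\mu_i)V^{-1},\qquad \Xi_{ij}=r\Theta_{ij}+\bar\omega_i\omega_j .
\]
The rows of $(\sbb_1\bv_1,\dots,\sbb_k\bv_k)$ are independent, with covariance proportional to $\Gamma+\Theta\circ\Gamma/\nu=V^\dag(1+S/\nu)V$. Hence
\begin{equation}\label{pb}
(\det\Gamma)^{\beta(N-k)/2}\,\varpi_\sbb\propto\det(1+S/\nu)^{-\nu+\beta k/2}\,e^{-q(H)},\qquad q(H)=\Tr\big[HT(1+S/\nu)^{-1}T^\dag\big].
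\end{equation}
We have $T=\sqrt\nu z_0+\Omega$ with $\Omega=V{\rm diag}(\omega_i)V^{-1}$. Expanding,
\[
q(H)=2\sum_i(|\mu_i|^2-|\omega_i|^2)+\Tr\Omega^\dag\Omega-|z_0|^2\Tr S-2|z_0|^2\|g\|^2/r+o(1).
\]
The determinant in \eqref{pb} tends to $e^{-\Tr S}$, and \eqref{corner} tends to $e^{-\|g\|^2/r}$.

For the corner blocks put $\tilde\sa_i=\sqrt{\nu r}\,\sa_i=\mathsf y+\sqrt r\,G_i^\sa-\omega_ig$. Here $\mathsf y=\sqrt{\nu r}M^\sa$ has density $(\pi\nu r)^{-d_k}\exp(-\|z_0g/\sqrt r+\mathsf y/\sqrt{\nu r}\|^2)$. The number of scalar constraints is $k[1+\beta(k-1)]=d_k+\beta k(k-1)/2$, and rescaling each gives a factor $\nu r$. So the product of $\varpi_\sa$ and the conditional law of the $\tilde\sa_i$ is asymptotically proportional to
\begin{equation}\label{pa}
r^{\beta k(k-1)/2}\,e^{-|z_0|^2\|g\|^2/r}\,\mathfrak m(d\tilde\sa),\qquad
\mathfrak m(d\tilde\sa)=\Big[\int_{{\cal S}_k}d\mathsf y\;\varphi_{r\Theta}\big((\tilde\sa_i-\mathsf y+\omega_ig)_{i\le k}\big)\Big]\prod_id\tilde\sa_i .
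\end{equation}
Here $\varphi_{r\Theta}$ is the joint density of the $\sqrt r\,G_i^\sa$, and $d\tilde\sa_i$ is Lebesgue measure on $\{\tilde\sa_i\bv_i=0\}$. The map $(\mathsf y,\tilde\sa)\mapsto(\tilde\sa_i-\mathsf y)_i$ is injective, because $\mathsf yV=0$ forces $\mathsf y=0$. The integrand therefore has Gaussian decay, and the convergence holds against polynomials.

The three Gaussian factors in $g$ combine to $e^{-(1-|z_0|^2)\|g\|^2/r}=e^{-\|g\|^2}$. Also $\Tr(\Omega^\dag\Omega+rS)=\Tr\Gamma^{-1}(\Xi\circ\Gamma)$. Including $dw\propto r^{-d_k}dg$ and the factors $|\be_i^\#\be_i|^2$, everything in \eqref{KR} except the determinants becomes
\begin{equation}\label{weight}
r^{-2k}\,e^{-2\sum_i(|\mu_i|^2-|\omega_i|^2)}\;e^{-\Tr\Gamma^{-1}(\Xi\circ\Gamma)-\|g\|^2}\prod_i|\bv_i^\#g\bv_i|^2\;\mathfrak m(d\tilde\sa)\,dg\,d\Gamma .
\end{equation}

We also need the conditional behaviour of $E_j^\sbb$. Denote its first $k$ rows by $E_j^{\rm top}$ and the others by $E_j^{\rm rest}$. In each row, the covariance of $G_j^\sbb$ with the constraints is $O(\nu^{-1/2})$. The mean of the constraints is $O(\sqrt\nu)$ in the top rows and zero in the rest. After conditioning, the top rows of $G_j^\sbb$ are thus $O(1)$. The other rows remain independent, centred and circularly symmetric, and their covariance changes by $O(1/\nu)$. By the law of large numbers, in every $L^n$,
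\begin{equation}\label{LLN}
E_j^{\rm top}\to-\omega_j1,\qquad(E_i^{\rm rest})^\dag E_j^{\rm rest}\to\Theta_{ij}1,\qquad(E_i^{\rm rest})^\#E_j^{\rm rest}\to0 .
\end{equation}

\subsection{The determinants}

We now average $\prod_i|\Delta(M_i')|^{2\beta}$ over the unconditioned blocks $\sd_i$. In this subsection each index is repeated $\beta$ times, so that $i,j$ take $m=\beta k$ values and the product is $\prod_{i\le m}|\Delta(M_i')|^2$.

Let $\mathbb F$ consist of the real quaternions ($\beta=1$), the matrices ${\rm diag}(q,\bar q)$ ($\beta=2$), or the real scalars ($\beta=4$). Its elements commute with ${\cal A}$ and obey $q^\#=q^\dag$. Averaging $q^\dag(\cdot)q$ over unit $q\in\mathbb F$ projects $2\times2$ matrices onto ${\cal A}$. Let $A_i$ be fixed matrices of the class. Let $Y_i$ be jointly Gaussian on the range of a coordinate projector $\Pi$, with $C_{ij}>0$ times the standard covariance. Then
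\begin{equation}\label{HS}
\Big\langle\prod_{i\le m}|\Delta(A_i+Y_i)|^2\Big\rangle=\Big\langle\Delta\begin{pmatrix}\bigoplus_iA_i&i\hat Q\otimes\Pi\\ i\hat Q^\dag\otimes\Pi&\bigoplus_iA_i^\dag\end{pmatrix}\Big\rangle_{\hat Q},
\end{equation}
where the $\hat Q_{ij}\in\mathbb F$ are independent isotropic Gaussians with $\langle|\hat Q_{ij}|^2\rangle=C_{ij}$. This is the duality of \cite{NK,FL,F26} with general sources. To check it, use Grassmann vectors with $\psi^\#=\psi^TJ$ and write $\Delta(M)=\int d\psi\,e^{\psi^\#M\psi/2}$. Take vectors $\psi_i$ for $A_i+Y_i$ and $\chi_i$ for its adjoint. By the projection property, the average over $Y$ produces $\exp\sum_{ij}\langle\tr\hat Q_{ij}^\dag\Pi\psi_i\psi_i^\#\Pi\hat Q_{ij}\chi_j\chi_j^\#\rangle$. This equals $\exp[-\frac12\sum_{ij}\langle(\psi_i^\#\hat Q_{ij}\Pi\chi_j)^2\rangle]$, which is also what the average over $\hat Q$ produces on the right.

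Before applying \eqref{HS}, multiply the first $k-1$ rows and columns of $M_i'$ by $(\nu r)^{1/4}$, and the others by $\nu^{-1/4}$. The blocks become $\tilde\sa_i'$, $r^{1/4}\sbb_i'$ and $\sd_i/\sqrt\nu$, and a factor $\propto r^{-m(k-1)}$ comes out. Now $\hat Q_{ij}=(1+\Theta_{ij}/\nu)^{1/2}Q_{ij}$, where $Q$ has density $\propto e^{-N\tr Q^\dag Q}$. By \eqref{W}, each of the last $N-2k$ coordinates carries the same matrix
\[
\mathsf M=\begin{pmatrix}-z_0-\omega/\sqrt\nu&i\hat Q\\ i\hat Q^\dag&-\bar z_0-\bar\omega/\sqrt\nu\end{pmatrix},\qquad\omega={\rm diag}(\omega_i).
\]
Eliminating these coordinates by a Schur complement gives
\begin{equation}\label{J}
\Big\langle\prod_{i\le m}|\Delta(M_i')|^2\Big\rangle_\sd\propto r^{-m(k-1)}\int dQ\;e^{-N\tr Q^\dag Q}\,\Delta(\mathsf M)^{N-2k}\;\mathsf P .
\end{equation}
The factor $\mathsf P$ is a Pfaffian of fixed size. Since the entries of $\mathsf M^{-1}$ commute with ${\cal A}$, it is a polynomial in $\mathsf M$, $\mathsf M^{-1}$, $w$, $\tilde\sa_i'$, $L_{ji}\bn_i$, the left sides of \eqref{LLN}, and their conjugates. Its poles are cancelled by a fixed power of $\Delta(\mathsf M)$.

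At leading order $\Delta(\mathsf M)=\prod_j(|z_0|^2+x_j)$, where the $x_j$ are the $m$ eigenvalues of $Q^\dag Q$. The function $\ln(|z_0|^2+x)-x$ has a unique and nondegenerate maximum at $x=r>0$. Put $Q=U_0(r+P/\sqrt\nu)^{1/2}$, with $U_0$ unitary and $P$ Hermitian over $\mathbb F$. Then $dQ\propto\prod_jx_j^{2/\beta-1}dP\,dU_0$, which supplies $r^{2k-m}$. For $\omega=0$ and $\Theta=0$,
\begin{equation}\label{inv}
\mathsf M^{-1}=-\begin{pmatrix}\bar z_0U_0\varrho U_0^\dag&iQ\varrho\\ i\varrho Q^\dag&z_0\varrho\end{pmatrix},\qquad\varrho=(1+P/\sqrt\nu)^{-1}.
\end{equation}
Expand $\ln\Delta=\tr\ln$ around this matrix, to second order in $\omega/\sqrt\nu$ and first order in $\Theta/\nu$. With $\mathsf s=\bar z_0U_0^\dag\omega U_0+z_0\bar\omega$, and up to $o(1)$,
\begin{align}
\nu\big[\ln\Delta(\mathsf M)-\tr Q^\dag Q\big]
&=-\nu mr+2\sqrt\nu\,{\rm Re}(\bar z_0\tr\omega)-\tfrac12\tr P^2-\tr P\mathsf s-{\rm Re}(\bar z_0^2\tr\omega^2)+r\sum_{ij}(\Theta_{ij}+\omega_i\bar\omega_j)|U_{0,ij}|^2\nonumber\\
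&=-\nu m+\sum_{i\le m}(|\mu_i|^2-|\omega_i|^2)-\tfrac12\tr(P+\mathsf s)^2+\sum_{ij}\Xi_{ji}|U_{0,ij}|^2 .\label{action}
\end{align}
The exponent in \eqref{J} is $N/\nu=2/\beta$ times this. The Gaussian integral over $P$ does not depend on $\mathsf s$.

In a small fixed neighbourhood of $Q^\dag Q=r$, the same expansion bounds the real part of \eqref{action} by the first two terms of its first line plus $C-\frac14\tr P^2$. The complement of that neighbourhood is exponentially suppressed, because the maximum is unique and the weight is Gaussian at infinity. Laplace's method is thus justified. It also shows that the integral in \eqref{J}, divided by the resulting prefactor, is bounded by a polynomial in the norms of $\tilde\sa_i$ and $\sbb_i$, uniformly in $N$ and $w$.

It remains to find $\mathsf P$ at the saddle. As $w\to0$, each of the $k$ middle coordinates in \eqref{W} carries the matrix $i\sqrt r\left(\begin{smallmatrix}0&U_0\\U_0^\dag&0\end{smallmatrix}\right)$. Eliminating them gives a factor $r^{mk}$. In the remaining Schur complement the corrections to the diagonal blocks vanish, by the last limit in \eqref{LLN}. By \eqref{inv}, the lower off-diagonal block has the entries
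\[
i\,(U_0^\dag)_{ij}\big[(\sbb_i'^{\,\rm top})^\dag\sbb_j'^{\,\rm top}+r\,(\sbb_i'^{\,\rm rest})^\dag\sbb_j'^{\,\rm rest}\big]\longrightarrow i\,\mathsf Y_{ij},\qquad
\mathsf Y_{ij}=(U_0^\dag)_{ij}\sum_{l,l'\le k}\Xi_{ll'}\,\bn_i^\dag L_{li}^\dag L_{l'j}\bn_j ,
\]
where we used \eqref{solve} and \eqref{LLN}. The powers of $r$ add up to $-m(k-1)+(2k-m)+mk=2k$. Hence \eqref{J} is asymptotically proportional to
\begin{equation}\label{Jlim}
r^{2k}\,e^{2\sum_{i\le k}(|\mu_i|^2-|\omega_i|^2)}\,{\cal J},\qquad
{\cal J}=\int dU_0\;e^{\frac2\beta\sum_{ij}\Xi_{ji}|U_{0,ij}|^2}\,\Delta\begin{pmatrix}\bigoplus_i\tilde\sa_i'&i\mathsf Y^\#\\ i\mathsf Y&\bigoplus_i\tilde\sa_i'^\dag\end{pmatrix}.
\end{equation}
The prefactors of \eqref{weight} and \eqref{Jlim} cancel, and we are left with
\begin{equation}\label{Rlim}
{\cal R}_k(r\Theta,\omega)=\int d\Gamma\;e^{-\Tr\Gamma^{-1}(\Xi\circ\Gamma)}\int_{{\cal S}_k}dg\;e^{-\|g\|^2}\prod_{i\le k}|\bv_i^\#g\bv_i|^2\int\mathfrak m(d\tilde\sa)\;{\cal J}.
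\end{equation}
The point $z_0$ enters this expression only through $r\Theta$.

\subsection{Dominated convergence}

Write $\varpi_\sa\propto e^{-q_\sa}/\det{\rm Cov}$, where Cov is the covariance of the corner constraints. The part of Cov due to $G$ has $d_k$ eigenvalues that are at least $1/\Tr\Gamma^{-1}$, because the constraints of $x\in{\cal S}_k$ have total squared norm at least $\tr(V^\dag x^\dag xV)$. The part due to the $G_i$ is at least $\theta/\nu$. Therefore
\[
1/\det{\rm Cov}\le C\,\nu^{\beta k(k-1)/2}(\Tr\Gamma^{-1})^{d_k},
\]
and this power of $\nu$ is the one already extracted in \eqref{pa}.

Each of the exponents $q_\sa$ and $q(H)$ is the least total squared norm of the corresponding blocks of $G,G_1',\dots,G_k'$ that is compatible with the constraints. The minimizer is the conditional mean. The choice $M=E_i=0$ in the first $k$ columns is compatible, so $q_\sa\le C\|g\|^2$ and $q(H)\le C\nu$. Conditioning also reduces Gaussian covariances. By \eqref{solve}, all conditional moments of the norms of $\tilde\sa_i$ and $\sbb_i$ are then bounded by polynomials in $\|g\|$ and $\Tr\Gamma^{-1}$.

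Next we bound the exponents from below. Dropping the requirement of self-duality on the corner blocks can only lower the minimum, which gives $q_\sa\ge\frac12q(w^\dag w)$. Since $q$ is linear, $q_\sa+q(H)\ge\frac12q(1)+\frac12q(H)$. Factor $H=\mathsf L^\dag\mathsf L$ and $(1+S/\nu)^{-1}=\mathsf R\mathsf R^\dag$, with $\mathsf L,\mathsf R$ upper triangular and with diagonal entries in $(0,1]$. The matrix $T$ is upper triangular too, with each $\mu_i$ twice on its diagonal. Using $x\ge1+\ln x$, and writing $\mu_*=\max_i|\mu_i|$, we get
\[
q(H)=\Tr(\mathsf LT\mathsf R)(\mathsf LT\mathsf R)^\dag\ge\sum_{l=1}^{2k}|T_{ll}|^2\,\mathsf L_{ll}^2\mathsf R_{ll}^2\ge2\sum_i|\mu_i|^2+\mu_*^2\ln\frac{\det H}{\det(1+S/\nu)} .
\]
The same holds with $H$ replaced by $1$. Combine these bounds with \eqref{corner} and \eqref{pb}, and note that $\mu_*^2/\nu\to1-r$. For large $N$, the normalized integrand of \eqref{KR} is at most a fixed polynomial in $\|g\|$ and $\Tr\Gamma^{-1}$ times
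\[
\det(1+S/\nu)^{-r\nu/2}(\det H)^{r\nu/4}\le\big(1+\theta\,\Tr\Gamma^{-1}/\nu\big)^{-r\nu/2}\,e^{-\|g\|^2/2}.
\]
The last step uses $\Theta\circ\Gamma\ge\theta$, which follows from the Schur product theorem. The right side decreases with $\nu$. For one large fixed $\nu$ it absorbs the polynomial, and $\Gamma$ ranges over a bounded set. This is an integrable majorant, so the asymptotics in \eqref{claim} holds.

Finally, ${\cal J}\ge0$, since it is a limit of nonnegative quantities. At $\omega=0$ its part of top degree in $\tilde\sa$ is a positive multiple of $\prod_{i\le k}|\Delta(\tilde\sa_i')|^{2\beta}$. Hence ${\cal R}_k>0$ near $\omega=0$. At $z_0=0$ the integral of $R_k$ over a compact set is bounded, by \eqref{exp} and H\"older's inequality. So $c_{N,k}$ is bounded, which completes the proof of \eqref{claim}.

\section{Coinciding times and proof of the main result}

Let $M=G-\mu1$, with $G$ standard and $\mu\in\mathbb C$ arbitrary. For an independent standard $G'$ and $0<\epsilon\le1$, define
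\[
\delta_\epsilon=\Big\langle\ln\big|\Delta(M+\sqrt{\epsilon/N}\,G')/\Delta(M)\big|^2\Big\rangle_{G'} .
\]
We claim that, uniformly in $N$ and $\mu$,
\begin{equation}\label{smooth}
\delta_\epsilon\ge0,\qquad\av{\delta_\epsilon}\le\epsilon,\qquad\av{e^{\delta_\epsilon/4}}\le2e^{2\epsilon}.
\end{equation}
The first bound holds because $\ln|\Delta|$ is subharmonic on complex lines and $e^{i\phi}G'$ has the law of $G'$. For the second, the function $h(\mu)=\av{\ln|\Delta(G-\mu1)|^2}$ is radial and subharmonic, hence nondecreasing in $|\mu|$. Therefore $\av{\delta_\epsilon}=N\ln(1+\epsilon/N)+h(\mu/\sqrt{1+\epsilon/N})-h(\mu)\le\epsilon$.

For the third, Jensen's inequality, the expansion in minors and \eqref{gam} give $e^{\delta_\epsilon}\le\Lambda(2\epsilon)$, where $\Lambda$ is now formed from the singular values of $M$. Since $\Lambda$ decreases in each of them, \eqref{bounds} applies once we know that they stochastically dominate those of $G$. This follows from the usual comparison argument for Dyson's motion \cite{AGZ}. The singular values of a Brownian motion in ${\cal S}_N$ obey
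\[
d\sigma_j=\frac{db_j}{\sqrt2}+\frac14\Big[\frac1{\sigma_j}+\sum_{l\ne j}\frac{2\beta\sigma_j}{\sigma_j^2-\sigma_l^2}\Big]dt ,
\]
with independent real Brownian motions $b_j$. They stay in the convex set $0<\sigma_1<\dots<\sigma_N$, whose boundary corresponds to matrices of real codimension at least two. The drift of $\sigma_j$ increases with $\sigma_l$ for $l\ne j$. The difference of two solutions with the same noise thus solves a linear differential equation with nonnegative off-diagonal coefficients, and it stays componentwise nonnegative if it starts so. Start from $|\mu|+j\eta$ and from $j\eta$, run to time $1$, and let $\eta\downarrow0$. This proves \eqref{smooth}. By Cauchy--Schwarz it follows that $\av{\delta_\epsilon^n}\le C_n\sqrt\epsilon$ for every $n\ge1$.

Now take real, smooth, compactly supported $f_i$. By \eqref{OU}, ${\cal N}_{a_i}[f_i]$ is a linear statistic of $Z_i=Z(a_i/r+o(1))$. An eigenvalue $\mu=\sqrt\nu z_0+\omega$ of $Z_i$ corresponds to $\zeta=\sqrt{2/\beta}\,\omega+O(N^{-1/2})$, and
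\begin{equation}\label{PL}
{\cal N}_{a_i}[f_i]=\frac1\pi\int d^2\zeta\;\partial\bar\partial f_i(\zeta)\,\ln|\Delta(Z_i-\mu(\zeta)1)|^2 .
\end{equation}
Let ${\cal N}_i^\epsilon$ be the same statistic for $Z_i+\sqrt{\epsilon/(rN)}\,G'$, averaged over $G'$. Since $Z_i$ is a multiple $1+O(1/N)$ of a standard matrix, \eqref{smooth}, \eqref{PL} and Minkowski's inequality give
\begin{equation}\label{close}
\sup_N\av{|{\cal N}_{a_i}[f_i]-{\cal N}_i^\epsilon|^n}\le C_n\sqrt\epsilon\qquad(\epsilon\le r).
\end{equation}
On the other hand, use an independent copy of $G'$ in each factor of $\av{\prod_i{\cal N}_i^\epsilon}$. This moment is then an integral of $R_k$ against the $f_i$, with
\[
r\Theta_{ij}\to\tfrac\beta2\big[\min(a_i,a_j)+\epsilon\delta_{ij}\big].
\]
The limit is positive definite and does not depend on $z_0$. By \eqref{claim}, all joint moments of the ${\cal N}_i^\epsilon$ are bounded, and they differ by $o(1)$ from their values at $z_0=0$. Let $N\to\infty$ and then $\epsilon\to0$, using \eqref{close} and H\"older's inequality. The joint moments of the ${\cal N}_{a_i}[f_i]$ therefore have the same limits as at the origin, which were identified in Sec.~\ref{sec:origin}.

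By \eqref{exp} these moments determine the limiting law, so \eqref{main} holds for smooth $f_i$. A general $f_i$ lies between two smooth functions whose integrals are arbitrarily close. The limiting mean density is $1/\pi$ and all higher moments are bounded, so \eqref{main} extends to it.

If the $a_i$ are distinct, no extra noise is needed. For a constant $b$ we can write $e^{-|t_i-t_j|/2}=(1+b/N)^{-1}(1+\Theta_{ij}/\nu)$, where $\Theta_{ij}\to\frac\beta2\big(b-\frac{|a_i-a_j|}{2r}\big)$. For large $b$ this is the triangular kernel, which is positive definite, so \eqref{claim} applies directly. The integrals of $R_k$ converge by \eqref{main}. Hence $c_{N,k}$ converges, and $R_k$ converges locally uniformly.

\section{Two-point function and number covariance}

By \eqref{main} and Sec.~\ref{sec:origin}, the limiting covariance can be computed from the pencil. The matrices $Z(0)-\zeta_1A/\sqrt N$ and $Z(a)-\zeta_2A/\sqrt N$ are complex multiples of two standard matrices whose correlation coefficient obeys
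\[
\alpha^2=\frac{|1+\zeta_1\bar\zeta_2/N|^2}{(1+|\zeta_1|^2/N)\,(1+(a+|\zeta_2|^2)/N)}=1-\frac{a+u}N+O(N^{-2}),\qquad u=|\zeta_1-\zeta_2|^2 .
\]
Represent the linear statistics as in \eqref{PL} and use \eqref{D}. Constants are annihilated by $\partial\bar\partial$, so for smooth $f_1,f_2$ and all $a\ge0$,
\begin{equation}\label{cov}
\lim_{N\to\infty}{\rm Cov}\big({\cal N}_0[f_1],{\cal N}_a[f_2]\big)=-\frac1{\pi^2}\int d^2\zeta_1\,d^2\zeta_2\;\partial\bar\partial f_1(\zeta_1)\,\partial\bar\partial f_2(\zeta_2)\,D(a+u).
\end{equation}
On functions of $u$ one has $(\partial\bar\partial)^2=\partial_u^2u^2\partial_u^2$, and $D''=-{\cal K}_\beta$. This gives \eqref{c}, which holds pointwise for $a>0$ by the locally uniform convergence just proved. In the decomposition $K_\beta=1+(K_\beta-1)$, the constant contributes $2a^2/(a+u)^3$ to $c_a$. At $a=0$ it becomes the contact term $\pi^{-1}\delta^{(2)}(\zeta_1-\zeta_2)$ of the covariance.

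In Fourier space the right side of \eqref{cov} equals
\[
\int\frac{d^2\varkappa}{(2\pi)^2}\,\hat f_1(\varkappa)\overline{\hat f_2(\varkappa)}\;\frac{|\varkappa|^4}{16\pi}\int_0^\infty\frac{K_\beta(\lambda)}{\lambda^3}\,e^{-\lambda a-|\varkappa|^2/4\lambda}\,d\lambda .
\]
The multiplier is bounded in $\varkappa$, so the formula extends to the indicator of a disk of radius $\sqrt y$. Its transform is $2\pi\sqrt y\,J_1(|\varkappa|\sqrt y)/|\varkappa|$. Weber's integral is $\int_0^\infty\varkappa J_1^2(\varkappa\sqrt y)e^{-\varkappa^2/4\lambda}d\varkappa=2\lambda e^{-2\lambda y}I_1(2\lambda y)$. Applying $4\lambda^2\partial_\lambda$ to it gives
\[
\int_0^\infty\varkappa^3J_1^2(\varkappa\sqrt y)\,e^{-\varkappa^2/4\lambda}d\varkappa=16\lambda^3y\,e^{-2\lambda y}\big[I_0(2\lambda y)-I_1(2\lambda y)\big].
\]
Therefore
\[
\lim_{N\to\infty}{\rm Cov}(n_1,n_\alpha)=2y^2\int_0^\infty K_\beta(\lambda)\,e^{-\lambda(a+2y)}\big[I_0(2\lambda y)-I_1(2\lambda y)\big]\,d\lambda .
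\]
Subtracting this from its value at $a=0$ and doubling yields \eqref{var}.

For the closed forms \eqref{closed}, note that the logarithm in $K_1$ is the convolution of $\mathbf 1_{|\lambda|<1/2}$ with $\lambda^{-1}\mathbf 1_{\lambda>1/2}$. Its Laplace transform is thus $2x^{-1}\sinh(x/2)E_1(x/2)$. For $K_4$ we use $-\int_0^2\ln|1-\lambda|\,e^{-\lambda x}d\lambda=2x^{-1}e^{-x}{\rm Shi}(x)$. In both cases the extra factor $\lambda$ acts as $-d/dx$, and \eqref{closed} follows.

\end{document}
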